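# Smooth invariance of the Maslov class of lagrangian fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that a diffeomorphism of the 4-ball that is the identity near the boundary, and carries one oriented lagrangian filling of a legendrian link to another, preserves the Maslov class and the lagrangian framing of every curve. Exactness is not assumed. The same conclusion holds for smooth isotopies in any symplectic 4-manifold with convex boundary, and for closed, homologically essential lagrangian surfaces. Consequently, a legendrian link remembers rotation and Thurston–Bennequin numbers of curves in the interior of its fillings. These elementary numbers distinguish the legendrian versions of twisted bands in an arbitrary oriented filling. They recover the sharp lower bound for twist knots without contact homology or knot Floer homology.

## 1 Introduction

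Let $\Lambda$ be an oriented legendrian link in the standard contact sphere $S^3=\partial B^4$. A *filling* of $\Lambda$ will mean a compact, oriented, embedded lagrangian surface $L\subset B^4$ that has boundary $\Lambda$, is cylindrical near $\Lambda$, and has no closed components. It need not be exact.

Two integers are attached to an immersed closed curve $\gamma$ in $L$, with tangent field $\tau$. The first is the Maslov index $\mu_L(\gamma)$. For the second, push $\gamma$ off $L$ in the normal direction that is symplectically orthogonal to $\tau$. The *framing number* $\lambda_L(\gamma)$ is the linking number of this push-off with $L$. When $\Lambda$ is a knot and $\gamma$ is parallel to it,
$$\mu_L(\gamma)=2\,\mathrm{rot}(\Lambda),\qquad \lambda_L(\gamma)=\mathrm{tb}(\Lambda).$$
Thus $\mu_L$ and $\lambda_L$ extend the classical invariants to the interior of $L$.

Legendrian links with the same smooth type and classical invariants were distinguished by Chekanov [Che] using holomorphic curves, and by Traynor [Tr] using generating functions. In both cases the distinction lies in a grading. Traynor's flypes, for example, preserve the smooth link but shift the indices of critical points, and so change the exponents of her polynomials. These indices are Maslov indices. This suggests asking whether the Maslov data can be read directly from a surface spanning the link, and whether further data of the same kind is missed by the gradings. For oriented fillings, both questions have positive answers.

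**Theorem 1.1** (See Corollary 4.3) *Let $L_0,L_1\subset B^4$ be connected fillings of the same legendrian link. Let $f$ be a diffeomorphism of $B^4$ that is the identity near $S^3$ and takes $L_0$ to $L_1$. Then, for every immersed closed curve $\gamma$ in $L_0$,*
$$\mu_{L_1}(f\gamma)=\mu_{L_0}(\gamma),\qquad \lambda_{L_1}(f\gamma)=\lambda_{L_0}(\gamma).$$

No compatibility between $f$ and the symplectic form is assumed. Theorem 4.2 gives the corresponding statement in other symplectic 4-manifolds with convex boundary. There is also a closed version.

**Theorem 1.2** (See Theorem 4.1) *Let $L_0,L_1$ be closed, connected, orientable lagrangian surfaces of positive genus in a closed symplectic 4-manifold $(X,\omega)$, with $[L_0]\neq0$ in $H_2(X;\mathbb R)$. Any diffeomorphism of $X$ that preserves $[\omega]$ and takes $L_0$ to $L_1$ preserves the Maslov homomorphism $H_2(X,L_0)\to\mathbb Z$. It also preserves the lagrangian framing along null-homologous curves.*

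The homological hypothesis is automatic in genus at least $2$. It cannot be dropped for tori: Yau [Y2] showed that smooth isotopies of the Clifford torus in $\mathbb R^4$ realize mapping classes that do not preserve its Maslov class.

The lagrangian framing of a null-homologous torus was studied by Eliashberg and Polterovich [EP]. Fintushel and Stern [FS] showed that it is a smooth invariant for certain tori in knot surgery manifolds, and Yau [Y1] extended its definition to pairs of surfaces. The model for Theorem 1.1 is the theorem of Lisca and Matić [LM]: Stein structures on one smooth 4-manifold with different Chern classes induce non-isotopic contact structures. That theorem was applied to lagrangian disks by Li and Tange [LT]. Rim-surgered symplectic surfaces in the ball were distinguished using transverse invariants by Juhász, Miller and Zemke [JMZ].

The proof uses Gompf's perturbation and sum constructions [G], together with Taubes' theorems [Ta1], [Ta2]. The idea of comparing Chern classes of differently glued symplectic sums occurs in McMullen and Taubes [MT]. Here a lagrangian surface is made symplectic with each of its two orientations. The two comparisons control the sum and the difference of $\mu_L$ and $2\lambda_L$.

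Theorem 1.1 gives an obstruction to legendrian isotopy. A diffeomorphism $\phi:(S^3,\Lambda)\to(S^3,\Lambda')$ is *realized by a legendrian isotopy* if it is isotopic, through diffeomorphisms taking $\Lambda$ to $\Lambda'$, to the time-one map of a contact isotopy.

**Theorem 1.3** (See Theorem 4.4) *Let $L,L'$ be connected fillings of $\Lambda,\Lambda'$, and let $g:(B^4,L)\to(B^4,L')$ be a diffeomorphism preserving all orientations. If $g|_{S^3}$ is realized by a legendrian isotopy, then $g$ preserves $\mu$ and $\lambda$.*

This applies to twisting a band in any filling. Fronts will be written as words, read from left to right, with strands numbered from the top. The letter $l_j$ is a left cusp creating strands $j,j+1$, the letter $r_j$ is a right cusp joining them, and $\sigma_j$ crosses them. The two-strand tangles
$$S=l_1\sigma_2r_3,\qquad Z=l_3\sigma_2r_1$$
are the same smooth half twist. Read from left to right, $S$ has an upward zigzag on its rising strand, and $Z$ has a downward zigzag on its falling strand.

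Let $\Lambda_0$ have a filling $L_0$, possibly disconnected. A *site* is a small disk in which the front of $\Lambda_0$ is $r_1l_1$, with the two upper branches oriented in the same horizontal direction. Choose $r$ disjoint sites and integers $m_1,\dots,m_r\geq0$. For words $w_i$ of length $2m_i$ in $S$ and $Z$, let $\Lambda_w$ be obtained by putting $w_i$ in place of the $i$th site. The empty word gives two parallel strands.

The smooth type $K$ of $\Lambda_w$ does not depend on $w=(w_1,\dots,w_r)$. Indeed, there are diffeomorphisms $\phi_{w,w'}:(S^3,\Lambda_w)\to(S^3,\Lambda_{w'})$ supported around the twist regions.

Let $A_i$ be the strand of $w_i$ that is oriented to the right. Let $s_i(w)$ and $z_i(w)$ be its numbers of upward and downward zigzags. Since $A_i$ rises in $m_i$ of the letters and falls in the other $m_i$, the pair $(s_i,z_i)$ takes every value in $\{0,\dots,m_i\}^2$.

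Form a graph $G$ with a vertex for each component of $L_0$ and an edge, directed from left to right, for each site. Assume that $G$ is connected. Then $s(w)$ and $z(w)$ are 1-cochains on $G$.

**Theorem 1.4** (See Theorem 6.1) *If $\phi_{w,w'}$ is realized by a legendrian isotopy, then $[s(w)]=[s(w')]$ and $[z(w)]=[z(w')]$ in $H^1(G;\mathbb Z)$. In particular, if $L_0$ is connected and $K$ has finite symmetry group $\mathrm{Sym}(K)$, the links $\Lambda_w$ represent at least*
$$\frac{1}{|\mathrm{Sym}(K)|}\prod_{i=1}^r(m_i+1)^2$$
*legendrian isotopy classes.*

Here $\mathrm{Sym}(K)$ is the group of isotopy classes of orientation-preserving diffeomorphisms of $S^3$ that preserve the oriented link $K$. It is finite when $K$ is hyperbolic. When $K$ is a knot, every $\Lambda_w$ has rotation number $0$ and the same maximal Thurston–Bennequin number [Cha]. The Maslov class records $z-s$. The framing records $z+s$, which can change while the Maslov class stays fixed.

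**Corollary 1.5** (See Corollary 6.2) *Let $K(n_1,n_2)$ be the boundary of the plumbing of two unknotted annuli with framings $-n_1,-n_2$, where $n_1,n_2\geq1$ and $n_1\neq n_2$. Then $K(n_1,n_2)$ has at least $\lceil (n_1n_2)^2/2\rceil$ legendrian representatives with $\mathrm{tb}=1$ and $\mathrm{rot}=0$.*

For $n_2=1$, these are twist knots, and the bound is the exact count of Etnyre, Ng and Vértesi [ENV]. Linearized contact homology, which agrees with generating family homology [FR], gives only a linear lower bound for these knots [EFM]. The quadratic bound was obtained using knot Floer homology [OS], [ENV]. For $n_2=2$, Földvári and Vértesi [FV] give an upper bound that is quadratic in $n_1$, matching the order of growth above.

**Remark/Question 1.6** Orientability is essential to the proof, and nothing is proved here about nonorientable fillings. Nor are the links of [Tr] in $\mathcal J^1(S^1)$ treated. *Is the Maslov class of a nonorientable exact filling a smooth invariant?*

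**Remark/Question 1.7** Theorem 1.4 is a lower bound and not a classification. *For a positive alternating link, do $\mu$ and $\lambda$ of a filling smoothly isotopic to the Seifert surface classify the representatives with maximal Thurston–Bennequin number?*

## 2 Membranes and Maslov Indices

Let $\Sigma$ be an orientable surface in a symplectic 4-manifold $(X,\omega)$, with normal bundle $\nu=TX|_\Sigma/T\Sigma$.

**Definition 2.1** A *membrane* on $\Sigma$ is a smooth map $u:F\to X$ from a compact oriented surface, such that $u|_{\partial F}$ is an immersion into $\Sigma$. The tangent field of this immersion is denoted by $\tau$. A *normal field* is a nowhere zero section of $\nu$ along $u|_{\partial F}$.

The interior of a membrane may meet $\Sigma$. Every class in $H_2(X,\Sigma)$ is represented by a membrane.

A lagrangian subbundle $\ell$ of $u^*TX|_{\partial F}$ has a Maslov index $\mu_\omega(u,\ell)$, which is constant under continuous deformations of the pair $(\omega,\ell)$. Two cases will be needed.

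First suppose that $\Sigma$ is lagrangian. Put $\mu_\omega(u)=\mu_\omega(u,T\Sigma)$. The functional $\omega(\tau,\cdot)$ descends to a nonzero functional on $\nu$. A normal field spanning its kernel is a *conormal field*. Conormal fields exist because $\nu$ is orientable, and any two are homotopic as normal fields. In $B^4$ they give the push-offs that define $\lambda_L$.

Next suppose that $\Sigma$ is symplectic. A normal field $n$ has a lift $\tilde n\in TX$ with $\omega(\tau,\tilde n)=0$, unique up to multiples of $\tau$. Put
$$m_\omega(u,n)=\mu_\omega\big(u,\operatorname{span}(\tau,\tilde n)\big).$$
Orient $\nu$ by the symplectic orientations of $X$ and $\Sigma$. If $n'$ makes a total of $k$ turns relative to $n$ along $\partial F$, then
$$m_\omega(u,n')=m_\omega(u,n)+2k. \tag{2.2}$$

The following lemma relates the two cases.

**Lemma 2.3** *Let $\Sigma$ be a closed lagrangian surface in a closed manifold $(X,\omega)$. Let $\eta$ be a closed 2-form restricting to an area form on $\Sigma$, and let $n$ be a conormal field for a membrane $u$. For all sufficiently small $s\ne0$, the surface $\Sigma$ is symplectic for $\omega_s=\omega+s\eta$, and*
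$$m_{\omega_s}(u,n)=\mu_\omega(u).$$

*Proof* The form $\omega_s$ is symplectic for small $s$, and restricts to $s\eta$ on $\Sigma$. Let $\tilde n$ be any lift of $n$, and complete $\tau$ to a frame $(\tau,\tau')$ of $T\Sigma$. The planes
$$\operatorname{span}(\tau,\ \cos\theta\,\tau'+\sin\theta\,\tilde n),\qquad 0\le\theta\le\pi/2,$$
are $\omega$-lagrangian. Hence $\mu_\omega(u)=\mu_\omega(u,\operatorname{span}(\tau,\tilde n))$.

Choose a vector field $e$ along $\partial F$ with $\omega(\tau,e)=1$, and set
$$\tilde n_s=\tilde n-\frac{s\,\eta(\tau,\tilde n)}{1+s\,\eta(\tau,e)}\,e .$$
Then $\omega_s(\tau,\tilde n_s)=0$. For small $s$, the image of $\tilde n_s$ in $\nu$ is a normal field homotopic to $n$. The $\omega_s$-lagrangian planes $\operatorname{span}(\tau,\tilde n_s)$ vary continuously through $s=0$. Their Maslov index is therefore constant, which proves the claim. ∎

## 3 Symplectic Sums

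Two published results will be used.

**Theorem 3.1** (Taubes [Ta1], [Ta2]) *Let $(M,\Omega)$ be a closed symplectic 4-manifold with $b^+>1$. Its canonical $\mathrm{Spin}^c$ structure $\mathfrak s_\Omega$ has Seiberg–Witten invariant $\pm1$. If $E$ is a line bundle and $\mathfrak s_\Omega\otimes E$ has nonzero invariant, then $c_1(E)\cdot[\Omega]\geq0$, with equality only if $E$ is trivial.*

It follows that *cohomologous symplectic forms $\Omega_0,\Omega_1$ on such a manifold have the same first Chern class*. Indeed, they induce the same orientation. Write $\mathfrak s_{\Omega_1}=\mathfrak s_{\Omega_0}\otimes E$. Applying the theorem to each form shows that both $c_1(E)\cdot[\Omega_0]$ and its negative are nonnegative. Thus $E$ is trivial.

**Theorem 3.2** (Gompf [G]) *Let $\Sigma\subset X$ and $\Sigma'\subset Y$ be closed, connected symplectic surfaces in closed symplectic 4-manifolds. Suppose that they have equal genus, equal area, and opposite self-intersection numbers. Then the complements of tubular neighborhoods can be glued along their boundaries to form a closed symplectic manifold. The symplectic form agrees with the given forms outside arbitrarily small prescribed neighborhoods of $\Sigma$ and $\Sigma'$.*

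To apply these results, two symplectic forms must first be matched near a surface. The second half of the next proof removes a possible discrepancy in the areas of membranes.

**Lemma 3.3** *Let $\omega_0,\omega_1$ be cohomologous symplectic forms on a closed 4-manifold $X$. Let $\Sigma$ be a closed, connected surface that is symplectic for both. There is an isotopy $\Phi_t$ of $X$, preserving $\Sigma$, such that*
$$\Phi_1^*\omega_1=\omega_0+d\theta$$
*for a 1-form $\theta$ vanishing near $\Sigma$.*

*Proof* The forms induce the same orientation on $X$, and give $\Sigma$ the same orientation and area. By Moser's theorem and isotopy extension, it may be assumed that they agree on $T\Sigma$.

They also induce the same orientation on $\nu$. The symplectic neighborhood theorem therefore identifies them near $\Sigma$ by a diffeomorphism that fixes $\Sigma$ and acts on $\nu$ by multiplication by a positive function. By uniqueness of tubular neighborhoods, its germ extends to an ambient isotopy fixing $\Sigma$. Thus it may be assumed that $\omega_0=\omega_1$ on a tubular neighborhood $\pi:U\to\Sigma$. Choose $\pi$ so that its fibers are symplectically orthogonal to $\Sigma$.

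Write $\omega_1-\omega_0=d\zeta$. The form $\zeta$ is closed on $U$, and is cohomologous there to $\pi^*\beta$ for a closed 1-form $\beta$ on $\Sigma$. Let $\rho$ be a function supported in $U$ and equal to $1$ near $\Sigma$. Define a vector field $v$ by
$$\iota_v\omega_1=-\rho\,\pi^*\beta .$$
Along $\Sigma$, the form $\pi^*\beta$ annihilates the symplectic complement of $T\Sigma$. Hence $v$ is tangent to $\Sigma$, and its flow $\Phi_t$ preserves $\Sigma$. Moreover,
$$\Phi_1^*\omega_1-\omega_0=d(\zeta+\zeta'),\qquad \zeta'=-\int_0^1\Phi_t^*(\rho\,\pi^*\beta)\,dt .$$
On a small tubular neighborhood of $\Sigma$, the form $\zeta'$ is closed and cohomologous to $-\pi^*\beta$. Hence $\zeta+\zeta'$ is exact there. Subtracting the differential of a function gives $\theta$. ∎

**Proposition 3.4** *In the situation of Lemma 3.3, suppose that $\Sigma$ has genus $g\geq1$ and $\Sigma\cdot\Sigma\geq2-2g$. Then, for every membrane $u$ on $\Sigma$ and every normal field $n$,*
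$$m_{\omega_0}(u,n)=m_{\omega_1}(u,n).$$

*Proof* The number $m_{\Phi_t^*\omega_1}(u,n)$ is independent of $t$. By Lemma 3.3, it may therefore be assumed that $\omega_1=\omega_0+d\theta$, with $\theta=0$ on a tubular neighborhood $U$ of $\Sigma$.

Choose compatible almost complex structures $J_0,J_1$ that agree on $U$. Their determinant line bundles are identified over $U$, so the difference of their first Chern classes lifts to a class
$$D\in H^2(X,U;\mathbb R).$$
The two boundary conditions defining $m_{\omega_0}(u,n)$ and $m_{\omega_1}(u,n)$ coincide. Hence
$$m_{\omega_1}(u,n)-m_{\omega_0}(u,n)=2\langle D,[u]\rangle .$$
It suffices to show that $D=0$.

Choose a K3 surface containing a smooth curve of genus $g$. This curve has square $2g-2$. Blow up $2g-2+\Sigma\cdot\Sigma$ points on it. The result is a simply connected Kähler surface $Y$, with $b^+(Y)=3$, containing a curve $\Sigma'$ of genus $g$ and square $-\Sigma\cdot\Sigma$. Scale the Kähler form so that $\Sigma'$ and $\Sigma$ have equal area. In the exact sequence
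$$0=H^1(Y;\mathbb R)\to H^1(Y\setminus\Sigma';\mathbb R)\to H^2(Y,Y\setminus\Sigma';\mathbb R)\to H^2(Y;\mathbb R),$$
the third group is generated by the Thom class. Its image is dual to $[\Sigma']\neq0$. Therefore
$$H^1(Y\setminus\Sigma';\mathbb R)=0. \tag{3.5}$$

Let $(M,\Omega_0)$ be the symplectic sum of $(X,\omega_0)$ and $Y$, with all changes to $X$ made well inside $U$. Classes in $H_2(Y)$ orthogonal to $[\Sigma']$ are represented in $Y\setminus\Sigma'$, so $b^+(M)\geq2$.

Extend $\theta$ by zero to $M$, and put $\Omega_1=\Omega_0+d\theta$. This form equals $\omega_1$ on $X\setminus U$ and equals $\Omega_0$ elsewhere. It is thus symplectic and cohomologous to $\Omega_0$. By Theorem 3.1,
$$c_1(\Omega_1)=c_1(\Omega_0).$$

Let $V\subset M$ be the complement of $X\setminus U$. It is homotopy equivalent to $Y\setminus\Sigma'$. The structures $J_0,J_1$ on $X\setminus U$ extend over $V$ by a common compatible almost complex structure. Consequently, $c_1(\Omega_1)-c_1(\Omega_0)$ is the image of $D$ under
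$$H^2(X,U;\mathbb R)\cong H^2(M,V;\mathbb R)\longrightarrow H^2(M;\mathbb R).$$
By (3.5), this map is injective. Hence $D=0$. ∎

## 4 Smooth Invariance

Let $f$ be a diffeomorphism taking an orientable lagrangian surface $L_0$ to a lagrangian surface $L_1$. It will be said that $f$ *preserves the Maslov and framing data* if, for every membrane $u$ on $L_0$:

1. $\mu_\omega(f\circ u)=\mu_\omega(u)$; and
2. the image under $df$ of a conormal field of $u$ makes a total of zero turns relative to a conormal field of $f\circ u$.

**Theorem 4.1** *Let $L_0,L_1$ be closed, connected, orientable lagrangian surfaces of genus $g\geq1$ in a closed symplectic 4-manifold $(X,\omega)$. Suppose that $[L_0]\neq0$ in $H_2(X;\mathbb R)$. If $f$ is a diffeomorphism with $f^*[\omega]=[\omega]$ and $f(L_0)=L_1$, then $f$ preserves the Maslov and framing data.*

*Proof* Put $\Sigma=L_0$, $\omega_0=\omega$, and $\omega_1=f^*\omega$. These forms are cohomologous, and $\Sigma$ is lagrangian for both. Its normal bundle is isomorphic to its cotangent bundle, so $\Sigma\cdot\Sigma=2g-2\geq0$.

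Orient $\Sigma$, and choose a closed 2-form with positive integral over it. After adding an exact form, this becomes a closed form $\eta$ restricting to a positive area form on $\Sigma$. For small $\varepsilon>0$, consider the four symplectic forms
$$\omega_j^\pm=\omega_j\pm\varepsilon\eta,\qquad j=0,1.$$
The surface $\Sigma$ is symplectic for all four. The two choices of sign induce opposite orientations on $\Sigma$ and the same orientation on $X$. They therefore induce opposite orientations on $\nu$.

Fix a membrane $u$, and let $n_j$ be its conormal field for $\omega_j$. Let $k$ be the number of turns made by $n_0$ relative to $n_1$, using the orientation of $\nu$ for the plus sign. For sufficiently small $\varepsilon$, Lemma 2.3 and (2.2) give
$$m_{\omega_0^\pm}(u,n_0)=\mu_{\omega_0}(u),\qquad m_{\omega_1^\pm}(u,n_0)=\mu_{\omega_1}(u)\pm2k .$$
For each sign, $\omega_0^\pm$ and $\omega_1^\pm$ are cohomologous. Proposition 3.4 then gives
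$$\mu_{\omega_0}(u)=\mu_{\omega_1}(u)+2k,\qquad \mu_{\omega_0}(u)=\mu_{\omega_1}(u)-2k .$$
Thus $k=0$ and $\mu_{\omega_0}(u)=\mu_{\omega_1}(u)$. Since $\omega_1=f^*\omega$, these are the two required statements. ∎

Fillings are defined in the same way in any compact symplectic 4-manifold with strongly convex boundary.

**Theorem 4.2** *Let $(W,\omega)$ be a compact symplectic 4-manifold with strongly convex boundary. Let $L_0,L_1$ be connected fillings of a legendrian link $\Lambda\subset\partial W$. Let $f$ be a diffeomorphism that is the identity near $\partial W$ and takes $L_0$ to $L_1$. Suppose either that $\omega$ is exact, or that $f$ is isotopic to the identity relative to a neighborhood of $\partial W$. Then $f$ preserves the Maslov and framing data.*

*Proof* Under either hypothesis, $f^*\omega-\omega$ has a primitive vanishing near $\partial W$. This remains true whenever $W$ is enlarged along its boundary and $f$ is extended by the identity.

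First attach a piece of the symplectization of $\partial W$. Extend both fillings by the same oriented cobordism, from $\Lambda$ to its connected sum with two maximal right-handed trefoils. This cobordism is obtained by placing a punctured torus filling of each trefoil in a Darboux ball and joining it to $\Lambda$ by a saddle [EHK]. Both fillings now have genus at least $2$.

Next attach a Weinstein handle along each component of the new boundary link [W]. The lagrangian cores close the fillings to surfaces $\widehat L_0,\widehat L_1$ of genus $g\geq2$. Finally, attach a concave symplectic cap, which exists for every closed contact 3-manifold [EH].

The result is a closed symplectic manifold with a diffeomorphism that preserves the class of the symplectic form and takes $\widehat L_0$ to $\widehat L_1$. Since $\widehat L_0\cdot\widehat L_0=2g-2>0$, Theorem 4.1 applies. Membranes on $L_0$ in $W$ are membranes on $\widehat L_0$, with the same Maslov indices and conormal fields. ∎

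**Corollary 4.3** *If $W=B^4$ in Theorem 4.2, then $\mu_{L_1}(f\gamma)=\mu_{L_0}(\gamma)$ and $\lambda_{L_1}(f\gamma)=\lambda_{L_0}(\gamma)$ for every immersed closed curve $\gamma$ in $L_0$.*

*Proof* Every such curve bounds a membrane, so the first equality follows from condition (1). By condition (2), the image of the conormal push-off of $\gamma$ is homotopic, in the complement of $L_1$, to the conormal push-off of $f\gamma$. Since $f$ preserves linking numbers, the second equality follows. ∎

**Theorem 4.4** *Let $L,L'\subset B^4$ be connected fillings of $\Lambda,\Lambda'$. Let $g:(B^4,L)\to(B^4,L')$ preserve all orientations, and suppose that $\phi=g|_{S^3}$ is realized by a legendrian isotopy. Then $g$ preserves $\mu$ and $\lambda$.*

*Proof* Complete $B^4$ by attaching $[0,\infty)\times S^3$, and extend both fillings by cylinders. After an isotopy of maps of pairs, $g$ extends as $\mathrm{id}\times\phi$ on this end.

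Let $\kappa_t$ be a contact isotopy with $\kappa_1$ isotopic to $\phi$ as a map of pairs. Lift it to a hamiltonian isotopy of the symplectization, and cut off the hamiltonian in the ball. Its time-one map is a symplectomorphism $\Psi$ of the completion. For large $t$,
$$\Psi(t,x)=(t+a(x),\kappa_1(x))$$
for some function $a$ on $S^3$. Thus $\Psi(L)$ agrees with $\mathbb R\times\Lambda'$ at infinity.

The map $g\Psi^{-1}$ takes $\Psi(L)$ to $L'$. At infinity, it is a translation in $t$ depending on $x$, followed by $\mathrm{id}\times\phi\kappa_1^{-1}$. The translation can be removed by an isotopy preserving cylinders. By hypothesis, $\phi\kappa_1^{-1}$ is isotopic to the identity through maps preserving $\Lambda'$. Hence $g\Psi^{-1}$ is isotopic, through maps taking $\Psi(L)$ to $L'$, to a compactly supported diffeomorphism.

Corollary 4.3, applied in a large ball, shows that this diffeomorphism preserves $\mu$ and $\lambda$. These numbers are also preserved by $\Psi$ and by regular homotopies of curves. The result follows. ∎

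## 5 Twisted Band Calculations

The notation of Theorem 1.4 will now be used. Choose disjoint balls $B_i\subset S^3$ containing the sites.

Two standard constructions of oriented exact cobordisms are needed [Cha], [EHK], [BST]. A legendrian isotopy gives a cobordism that is smoothly isotopic to its trace. A site gives a saddle cobordism to the front with two parallel strands. Both cobordisms are cylindrical outside the region where the front changes.

**Lemma 5.1** *Each $\Lambda_w$ has a connected filling $L_w$, obtained from $L_0$ by adding one band for each site in a collar $[-T,0]\times S^3$. For any $w,w'$, there is a diffeomorphism*
$$g:(B^4,L_w)\to(B^4,L_{w'})$$
*that is supported in $[-T,0]\times\bigcup B_i$ and equals $\mathrm{id}\times\phi_{w,w'}$ near the boundary.*

*Proof* It suffices to work at one site. The first legendrian Reidemeister move removes the words $l_1\sigma_2r_1$ and $l_3\sigma_2r_3$. Together with the commutation of disjoint cusps, this gives legendrian isotopies
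$$S\,r_1=l_1\sigma_2r_3r_1\simeq l_1\sigma_2r_1r_1\simeq r_1,\qquad Z\,r_1=l_3\sigma_2r_1r_1\simeq l_3\sigma_2r_3r_1\simeq r_1 .$$
By induction, $r_1$ is legendrian isotopic to $w_ir_1$. The isotopy is supported in a ball $B'\subset B_i$ meeting $\Lambda_0$ in one unknotted arc. Follow it by the saddle from $w_ir_1l_1$ to $w_i$. This constructs $L_w$, which is connected because $G$ is connected.

Use the same saddle for $w$ and $w'$. The map $\phi=\phi_{w,w'}$ is supported around the twist region, inside $B'$ and away from the saddle. Thus $\mathrm{id}\times\phi$ matches the two cobordisms from just below the saddle to the top.

Below that level, the cobordisms may be replaced smoothly by the traces of ambient isotopies $\psi_t,\psi'_t$ supported in $B'$. The map
$$\chi=(\psi'_1)^{-1}\phi\,\psi_1$$
fixes $\partial B'$ and preserves the unknotted arc. Such a diffeomorphism is isotopic to the identity through diffeomorphisms with these two properties. Indeed, it can be made the identity near the arc, and the remaining solid torus has trivial mapping class group relative to its boundary.

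Let $\chi_t$ be such an isotopy from the identity to $\chi$. On the lower levels, define $g$ by $\psi'_t\chi_t\psi_t^{-1}$. This starts at the identity, ends at $\phi$, and matches the traces. ∎

Let $C$ be a simple cycle in $G$. Put $\epsilon_i=\pm1$ if $C$ traverses the $i$th edge forward or backward, and $\epsilon_i=0$ if it does not traverse that edge.

Represent $C$ by a closed curve $\gamma$ in $L_w$. Choose $\gamma$ so that, inside $[-T,0]\times B_i$, it runs only along a copy of $A_i$ in the top cylindrical collar, in the direction $\epsilon_i$. It avoids this region when $\epsilon_i=0$. Write
$$\Delta s_i=s_i(w')-s_i(w),\qquad \Delta z_i=z_i(w')-z_i(w).$$

**Lemma 5.2** *For the diffeomorphism $g$ of Lemma 5.1,*
$$\mu_{L_{w'}}(g\gamma)-\mu_{L_w}(\gamma)=2\sum_i\epsilon_i(\Delta z_i-\Delta s_i),$$
$$\lambda_{L_{w'}}(g\gamma)-\lambda_{L_w}(\gamma)=-\sum_i\epsilon_i(\Delta z_i+\Delta s_i).$$

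*Proof* Outside the chosen regions, the surfaces and curves coincide and $g$ is the identity. It therefore suffices to compare them along each $A_i$.

In the cylindrical collar, the tangent plane of the filling is spanned by $\partial_t$ and the tangent to the legendrian strand. Its contribution to the Maslov index is twice the rotation of that strand. A downward zigzag contributes $+1$ to the rotation number, and an upward zigzag contributes $-1$. This proves the first formula.

The conormal field in the collar is the Reeb field, which gives the contact framing. Close $A_i$ by a fixed legendrian arc outside the support of $\phi_{w,w'}$, and close its image in the same way. The map $\phi_{w,w'}$ preserves the Seifert framings of these knots. Hence the turning of the new contact framing relative to the image of the old one is the difference of their Thurston–Bennequin numbers.

The strand $A_i$ has no self-crossings, and each zigzag has two cusps. The difference is therefore $-(\Delta s_i+\Delta z_i)$. Each positive turn increases the linking number of the push-off with the filling by $\epsilon_i$. Summing proves the second formula. ∎

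## 6 Applications

The calculations of Section 5 now give the lower bounds. Let $N$ be the number of classes in $H^1(G;\mathbb Z)$ represented by cochains $c$ with $0\leq c_i\leq m_i$. If $L_0$ is connected, every edge of $G$ is a loop, and $N=\prod(m_i+1)$.

**Theorem 6.1** *If $\phi_{w,w'}$ is realized by a legendrian isotopy, then $[s(w)]=[s(w')]$ and $[z(w)]=[z(w')]$ in $H^1(G;\mathbb Z)$. If $\mathrm{Sym}(K)$ is finite, the links $\Lambda_w$ represent at least $N^2/|\mathrm{Sym}(K)|$ legendrian isotopy classes.*

*Proof* By Theorem 4.4, both expressions in Lemma 5.2 vanish. Hence $\Delta s$ and $\Delta z$ vanish on every simple cycle of $G$, and are coboundaries.

Choose one $w$ for each of the $N^2$ pairs $([s],[z])$. Suppose that several of the chosen links are legendrian isotopic to one of them, $\Lambda_{w_0}$. For each such $w$, choose a contact isotopy whose time-one map $\kappa_w$ takes $\Lambda_{w_0}$ to $\Lambda_w$. The map $\phi_{w_0,w}^{-1}\kappa_w$ defines an element of $\mathrm{Sym}(K)$.

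If $w$ and $w'$ give the same element, then $\phi_{w_0,w'}\phi_{w_0,w}^{-1}$ is realized by a legendrian isotopy. This composite is an allowed choice of $\phi_{w,w'}$, so the first statement forces $w=w'$. Each legendrian isotopy class therefore contains at most $|\mathrm{Sym}(K)|$ of the chosen links. ∎

**Corollary 6.2** *If $n_1,n_2\geq1$ and $n_1\neq n_2$, the knot $K(n_1,n_2)$ has at least $\lceil(n_1n_2)^2/2\rceil$ legendrian representatives with $\mathrm{tb}=1$ and $\mathrm{rot}=0$.*

*Proof* Start with two copies of the standard legendrian unknot, displaced slightly in the Reeb direction and oriented oppositely. In a short horizontal portion of the pair, insert the clasp $l_2\sigma_1\sigma_3r_2$. This gives the right-handed trefoil. Its evident Seifert surface is the plumbing of two annuli of framing $-1$.

Cut this front in two places by inserting facing cusps. Make the first cut across the doubled unknot, away from the clasp. Make the second across the two middle strands of the clasp, which then becomes
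$$(l_2\sigma_1r_2)(l_2\sigma_3r_2).$$
Both factors are removed by first Reidemeister moves. What remains is a doubled legendrian arc closed by cusps, and it retracts to the standard unknot. Thus the cut front $\Lambda_0$ has two sites and is filled by a disk.

Apply Theorem 6.1 with $m_i=n_i-1$. Each pair of letters adds a full twist to the corresponding band and lowers its framing by one. The resulting knot is $K(n_1,n_2)$, and $N=n_1n_2$. Every $L_w$ is a punctured torus, so every $\Lambda_w$ has $\mathrm{tb}=1$ and $\mathrm{rot}=0$ [Cha].

For $n_1\neq n_2$, this two-bridge knot has full symmetry group $\mathbb Z_2\oplus\mathbb Z_2$ and is invertible [Sa]. The subgroup preserving its orientation has order $2$, which gives the bound. ∎

The last application concerns different fillings of a single link. The *Maslov number* of $L$ is the nonnegative generator of the image of $\mu_L:H_1(L)\to\mathbb Z$.

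**Corollary 6.3** *Connected fillings of the same legendrian link with different Maslov numbers are not related by a diffeomorphism of $B^4$ that is the identity near the boundary. If a connected filling is defined by a generating family, then every filling smoothly isotopic to it relative to a neighborhood of the boundary has vanishing Maslov class.*

*Proof* The first statement follows from Corollary 4.3. The fiberwise Morse index of a generating family is an integer-valued Maslov potential, so the filling it defines has vanishing Maslov class. The second statement follows. ∎
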